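\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate,braket}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue,hypertexnames=false]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{defi}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\sexp}{\mathrm{exp}}
\newcommand{\eexp}{\mathrm{eexp}}
\newcommand{\CVBQP}{\mathsf{CVBQP}}
\newcommand{\BQP}{\mathsf{BQP}}
\newcommand{\PP}{\mathsf{PP}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\PsP}{\mathsf{P}^{\#\mathsf{P}}}
\newcommand{\Osc}{\textnormal{\textsc{OscIntEst}}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

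\title{Bosonic computations lie in the counting hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Circuits of Gaussian and cubic phase gates form the standard model of bosonic quantum computing, and they can reach doubly exponential energy in polynomial time. The best upper bounds stated so far for the corresponding class $\CVBQP$ are $\PSPACE$ \cite{URC25} and, if the energy is promised to be at most exponential, $\PP$ \cite{RMS25}. Here we show that $\CVBQP$ lies in a fixed level of the counting hierarchy, with no assumption on the energy. The proof gives constant-depth threshold circuits of exponential size for oscillatory integrals in polynomially many variables, with errors controlled by an estimate from Hodge theory. We also prove that $\CVBQP$ contains $\PsP$, so that $\CVBQP=\BQP$ if and only if $\BQP=\PP$. Finally, under the exponential energy promise we improve the upper bound from $\PP$ to $\BQP$. Any superpolynomial advantage of these circuits over qubits on decision problems therefore requires superexponential energy.
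\end{abstract}

\section{Introduction}

Quantum information can be stored in discrete-variable (DV) systems such as qubits, or in continuous-variable (CV) systems such as the modes of an optical or microwave field \cite{LB99,GKP01}. A single mode has infinitely many levels, and a few modes can do work that would occupy many qubits: three oscillators and one qubit suffice to factor integers \cite{BCCK24}. This leads to a basic question: \textit{how much more can be computed in polynomial time with modes than with qubits?}

Chabaud, Joseph, Mehraban and Motamedi \cite{CJMM26} made the question precise by introducing the class of problems solved by polynomial-size circuits of Gaussian and cubic phase gates, which we write $\CVBQP$. They proved $\CVBQP\subseteq\mathsf{EXPSPACE}$. Upreti, Rudolph and Chabaud \cite{URC25} then gave a simulation by coherent state decompositions, stated the bound $\CVBQP\subseteq\PSPACE$, and asked whether $\PSPACE$ can be replaced by $\PP$. Rudolph et al.\ \cite{RMS25} obtained $\PP$ for circuits whose energy stays at most exponential. They asked whether such circuits can be simulated in $\BQP$, and what happens without an energy bound.\footnote{For general circuits of polynomial depth, \cite{RMS25} still lists $\mathsf{EXPSPACE}$ as the best known bound. We note that the error analysis in \cite[Appendix D]{URC25} uses $\sum_i|c_i|^2\le1$ for the coefficients of a normalized superposition, which can fail for nonorthogonal states. Our proofs do not rely on \cite{URC25} or \cite{RMS25}.} The energy promise is a real restriction, since this gate set reaches doubly exponential energy \cite{CJMM26,RMS25}. In the other direction, strong lower bounds are known for other gate sets \cite{RMS25}, but for Gaussian and cubic phase gates even $\BQP\subseteq\CVBQP$ is listed as open in \cite{RMS26}.

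Here we prove, with no restriction on the energy, that
\begin{equation}\label{eq:summary}
\PsP\subseteq\CVBQP\subseteq\CH,
\end{equation}
where $\CH=\PP\cup\PP^{\PP}\cup\cdots\subseteq\PSPACE$ is the counting hierarchy. We also prove that computations of exponential energy lie in $\BQP$. Table~\ref{tab:bounds} compares these results with earlier ones.

\begin{table}[h]
\centering
\begin{tabular}{lll}
\hline
 & Earlier work & This work\\
\hline
Upper bound, any energy & $\mathsf{EXPSPACE}$ \cite{CJMM26}, $\PSPACE$ \cite{URC25} & $\CH$ (Theorem~\ref{theo:main})\\
Lower bound, any energy & containment of $\BQP$ open \cite{RMS26} & $\PsP$ (Theorem~\ref{theo:lower})\\
Upper bound, exponential energy & $\PP$ \cite{RMS25} & $\BQP$ (Theorem~\ref{theo:bqp})\\
\hline
\end{tabular}
\caption{Bounds on the power of polynomial-size circuits of Gaussian and cubic phase gates.}
\label{tab:bounds}
\end{table}

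Our upper bound builds on recent work that moved algebraic problems from $\PSPACE$ into $\CH$, namely Hilbert's Nullstellensatz \cite{AGS26} and the existential theory of the reals \cite{Mei26,Ope26}, following the earlier treatment of straight-line programs in \cite{ABKM09}. Those results concern algebraic numbers. Output probabilities of bosonic circuits are integrals in many variables, and our main task is to reduce such integrals to algebraic computations of singly exponential size.

Section~\ref{sec:results} states the results and assembles the proof of the upper bound. Section~\ref{sec:discussion} discusses consequences and open problems, and Section~\ref{sec:methods} collects definitions and tools. The remaining proofs are in the appendices.

\section{Results}\label{sec:results}

We fix the model in Section~\ref{sec:preli} and state the main results in Section~\ref{sec:main}. The upper bound is derived in Sections~\ref{sec:reduction} and~\ref{sec:algo}. Section~\ref{sec:limits} explains the lower bound and the role of energy.

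\subsection{Preliminaries}\label{sec:preli}

All scalings refer to a size parameter $s$. We write $\poly$, $\sexp$ and $\eexp$ for quantities bounded by $p(s)$, $2^{p(s)}$ and $2^{2^{p(s)}}$ for some polynomial $p$. A task can be done \emph{to precision $1/\eexp$} if it can be done with additive error $2^{-2^{p(s)}}$ for every fixed polynomial $p$.

The state space of $m$ modes is $L^2(\R^m)$, with quadratures satisfying $[\hat q_j,\hat p_k]=i\delta_{jk}$. The Fock state $\ket\nu$ has the Hermite function $\varphi_\nu$ as its wave function. The \emph{energy} of a state is its mean total particle number. A Gaussian gate acts on the quadratures by a symplectic matrix and a displacement, which determine it up to a phase. We consider circuits
\begin{equation}\label{eq:circuit}
\hat U=\hat G_L\,e^{i\gamma_L\hat q_1^3}\,\hat G_{L-1}\cdots\hat G_1\,e^{i\gamma_1\hat q_1^3}\,\hat G_0
\end{equation}
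with Gaussian gates $\hat G_j$, and their output probabilities
\begin{equation}
P(\nu)=\bigl\|(\bra\nu\otimes\mathbb I)\,\hat U\ket0^{\otimes m}\bigr\|^2 .
\end{equation}
The symplectic matrices, displacements and cubicities $\gamma_j$ are rational, and $s$ is the total length of their description. Gates given by angles and squeezing parameters are covered at the end of Appendix~\ref{app:path}.

\begin{defi}[$\CVBQP$ \cite{CJMM26,URC25,RMS25}]\label{def:cvbqp}
A language is in $\CVBQP$ if a polynomial-time algorithm maps each input to a circuit \eqref{eq:circuit} and polynomially bounded integers $0\le E\le a<b$, such that the outcome $\nu$ lies in $[b,b+E]$ with probability above $2/3$ on yes instances, and in $[a-E,a]$ with probability above $2/3$ on no instances. It is in $\CVBQP_{\sexp}$ if, in addition, the energy after every gate is at most $\sexp$.
\end{defi}

\noindent As in \cite{RMS25}, the circuit is generated from the input. An input supplied as a coherent state can be absorbed into $\hat G_0$.

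A polynomial has \emph{exponential size} if it has $\poly$ variables, degree $\sexp$, and coefficients in $\Q[i]$ of $\sexp$ bits. It is given by the table of its coefficients. A computation is \emph{shallow} if it is done by a uniform family of threshold circuits of constant depth and size $\sexp$. Each output bit of a shallow computation on a polynomial-time computable input can be decided in $\CH$ (see Section~\ref{sec:shallow}).

\subsection{Main result}\label{sec:main}

\begin{theo}\label{theo:main}
For every circuit \eqref{eq:circuit} and every $\nu\le\sexp$, the bits of an approximation of $P(\nu)$ to precision $1/\eexp$ can be computed in a fixed level of the counting hierarchy. In particular,
\begin{equation}
\CVBQP\subseteq\CH .
\end{equation}
\end{theo}

\noindent Thus $\CVBQP$ is strictly smaller than $\PSPACE$, unless $\PSPACE$ equals a finite level of $\CH$. Two further results complement this bound.

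\begin{restatable}{theo}{theolower}\label{theo:lower}
$\PsP\subseteq\CVBQP$.
\end{restatable}

\begin{restatable}{theo}{theobqp}\label{theo:bqp}
$\CVBQP_{\sexp}\subseteq\BQP$.
\end{restatable}

\noindent Theorems~\ref{theo:main} and~\ref{theo:lower} turn the comparison of modes with qubits into a familiar question about qubits alone.

\begin{coro}\label{coro:iff}
$\BQP\subseteq\CVBQP$, with equality if and only if $\BQP=\PP$.
\end{coro}
\begin{proof}
Theorem~\ref{theo:lower} gives $\BQP\subseteq\PP\subseteq\CVBQP$, which proves the inclusion and one implication. Conversely, $\PP^{\BQP}=\PP$ \cite{FR99}. So $\BQP=\PP$ implies $\CH=\BQP$, and Theorem~\ref{theo:main} applies.
\end{proof}

\subsection{From circuits to integrals}\label{sec:reduction}

Let $\mu$ be the Cauchy probability measure, $d\mu(y)=dy/(\pi(1+y^2))$. We call a rational function $R=h/Q$ \emph{admissible} if $h$ and $Q$ are real polynomials of exponential size with $Q\ge1$ and $|h|\le Q$ on $\R^n$.

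\begin{defi}[\Osc]
Given an admissible function $R$ and a real polynomial $f$ of exponential size, both in $n$ variables, compute $\int_{\R^n}R\,e^{if}\,d\mu^n$ to precision $1/\eexp$.
\end{defi}

We reduce circuits to this problem in two steps. An \emph{elementary gate} is either the Fourier transform $\hat F$ on all modes, with kernel $(2\pi)^{-m/2}e^{-ix\cdot y}$, or a gate $e^{if(\hat q)}$ with $f\in\Q[q_1,\dots,q_m]$ of degree at most three.

\begin{restatable}[Normal form]{lem}{lemnormal}\label{lem:normal}
A circuit \eqref{eq:circuit} can be rewritten in polynomial time, up to a global phase, as a product of elementary gates. On vacuum input, the energy after each elementary gate is at most $\eexp$. It is at most $\sexp$ if this holds after each gate of the original circuit.
\end{restatable}

\begin{restatable}[Path integral]{lem}{lempath}\label{lem:path}
From the normal form of a circuit, an integer $\nu\le\sexp$ and a target error $\varepsilon\ge1/\eexp$, one can shallowly compute an instance $(R,f)$ of \Osc{} and a constant $C\le\eexp$, which is a positive rational multiple of a power of $\sqrt\pi$, such that
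$\bigl|P(\nu)-C\int R\,e^{if}d\mu^n\bigr|\le\varepsilon$.
\end{restatable}

\noindent The proofs are in Appendices~\ref{app:normal} and~\ref{app:path}. The energy bound allows us to insert a very wide Cauchy damping factor after each layer, which makes the sum over paths converge absolutely. The energy then affects only the bit length of the coefficients, and the number of variables stays polynomial.

\subsection{A classical algorithm for \Osc}\label{sec:algo}

\begin{theo}\label{theo:osc}
\Osc{} can be solved by a shallow computation.
\end{theo}

\noindent Together with Lemmas~\ref{lem:normal} and~\ref{lem:path}, this proves the first statement of Theorem~\ref{theo:main}. The second follows by summing the approximations over $\nu\in[b,b+E]$ and comparing with $1/2$.

The integrand can vary on doubly exponentially small scales, so a uniform grid would need doubly exponentially many points. We first show that exponentially many well-placed points suffice when $f=0$, then that they can all be found in constant depth, and finally we restore the oscillations.

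\subsubsection{Piecewise polynomial approximation of partial integrals}

The main analytic step says that after any number of variables have been integrated out, the result is close to a piecewise polynomial in the next variable. The breakpoints are determined by the roots of a single polynomial.

\begin{restatable}[Partial integrals]{lem}{lempieces}\label{lem:pieces}
Let $R(x,t,y)$ be admissible on $\R^k\times\R\times\R^N$, and let $F(x,t)=\int R(x,t,y)\,d\mu^N(y)$. Given integers $1\le T,\varepsilon^{-1}\le\eexp$, one can shallowly compute a polynomial $\Delta\in\Q[x,t]$ of exponential size that is monic in $t$, a set $\mathcal C$ of $\sexp$ rationals, and an integer $K\le\sexp$ with the following property. Let $x\in[-T,T]^k$, and let $I\subseteq[-T,T]$ be an interval whose interior contains none of the \emph{breakpoints}
\[
\re\rho+c,\qquad \rho\in\C,\quad\Delta(x,\rho)=0,\quad c\in\mathcal C .
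\]
Then on $I$ the function $F(x,\cdot)$ is within $\varepsilon$ of a polynomial of degree less than $K$, and $1+t^2$ varies by a factor of at most $2$.
\end{restatable}

\noindent The proof is in Appendix~\ref{app:pieces}. After a small perturbation, $F(x,t)$ is a period of a holomorphic form on a projective hypersurface that is smooth whenever $\Delta(x,t)\ne0$. It therefore continues analytically to every disc free of roots of $\Delta$. Lairez, Mezzarobba and Safey El Din \cite{LMS19} also use periods, one variable at a time, to compute volumes by solving differential equations. We solve no differential equation. What we need is a doubly exponential bound on the continuation, and we obtain it from Simpson's estimate for variations of Hodge structure (Lemma~\ref{lem:hodge}).

\subsubsection{Nested quadrature in constant depth}

Lemma~\ref{lem:pieces} gives a quadrature rule for each variable $x_k$, with $\sexp$ nodes $t_{k,a}$ and weights $w_{k,a}$ that depend on $x_{<k}=(x_1,\dots,x_{k-1})$. Nesting these rules gives a sum of $\sexp^n=\sexp$ terms. Each polynomial $\Delta_k$ is computed directly from $R$, so degrees do not compound from one variable to the next.

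Finding the coordinates of a node one after another would take $n$ rounds, and would give only a $\PSPACE$ algorithm. However, every node is determined by a solution of one of $\sexp$ triangular polynomial systems, each with $\sexp$ solutions. We can therefore list all candidate coordinates in advance and check the $n$ rounds simultaneously, as in Algorithm~\ref{algo:quad}.

\begin{algorithm}[ht]
\textbf{Input:} an admissible function $R(x_1,\dots,x_n)$.

For all $k$ in parallel, compute $\Delta_k$ and $\mathcal C_k$, which define $t_{k,a}(\cdot)$ and $w_{k,a}(\cdot)$.

Compute a list $\mathcal A$ of $\sexp$ rationals approximating every coordinate of every node.

For all index sequences $\mathbf a=(a_1,\dots,a_n)$ in parallel, select the first $x^{\mathbf a}\in\mathcal A^n$ that satisfies $x^{\mathbf a}_k\approx t_{k,a_k}(x^{\mathbf a}_{<k})$ for every $k$.

\textbf{return} $\sum_{\mathbf a}R(x^{\mathbf a})\prod_kw_{k,a_k}(x^{\mathbf a}_{<k})$.
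\caption{Integration of an admissible function}\label{algo:quad}
\end{algorithm}

\begin{restatable}[Rational integrals]{lem}{lemrational}\label{lem:rational}
For admissible $R$, Algorithm~\ref{algo:quad} shallowly computes $\int R\,d\mu^n$ to precision $1/\eexp$.
\end{restatable}

\noindent The proof, which specifies the rules and tolerances, is in Appendix~\ref{app:rational}.

\subsubsection{Restoring the oscillations}

\begin{proof}[Proof of Theorem~\ref{theo:osc}]
The identity $\int e^{it}(1+(t-f)^2)^{-1}dt=\pi e^{if-1}$ moves all oscillations into one variable:
\begin{equation}
\int R\,e^{if}d\mu^n=\frac e\pi\int_\R e^{it}F(t)\,dt,\qquad
F(t)=\int\frac{R(y)}{1+(t-f(y))^2}\,d\mu^n(y).
\end{equation}
The last integrand is admissible. Put $T=2^{2^s}$ and $\varepsilon=T^{-2}$. We have
\begin{equation}\label{eq:tail}
\int_{|t|>T}|F(t)|\,dt\le\pi\,\mu^n(|f|>T/2)+4/T .
\end{equation}
For $Y\le\eexp$ we have $|f|\le\eexp$ on $[-Y,Y]^n$, and this cube has measure at least $1-n/Y$. Replacing $s$ by a large enough polynomial in $s$ therefore brings \eqref{eq:tail} below any target $1/\eexp$.

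Apply Lemma~\ref{lem:pieces} with $k=0$, and approximate the breakpoints by Lemma~\ref{lem:roots}. Shrinking each piece slightly gives $\sexp$ disjoint rational intervals that avoid the breakpoints and cover $[-T,T]$ up to length $1/T$. As $|F|\le1$, the omitted part contributes at most $1/T$. On each interval, evaluate $F$ within $\varepsilon$ at the $K$ rescaled nodes of Section~\ref{sec:nodes}, using Lemma~\ref{lem:rational}, and form the interpolating polynomial $p$. By \eqref{eq:lebesgue}, $|F-p|\le(1+4K)\varepsilon$ on the interval. Integrate $e^{it}p(t)$ using its primitive $-ie^{it}\sum_{j<K}i^jp^{(j)}(t)$.

The total interpolation error is at most $2(1+4K)/T=2^{\poly(s)-2^s}$, which is also below the target once $s$ is enlarged. There are constantly many stages, each of them shallow.
\end{proof}

\subsection{Limits on improved simulation}\label{sec:limits}

Theorem~\ref{theo:lower} shows that any general simulation must be able to count. In particular, the inclusion $\CVBQP\subseteq\PP$ raised in \cite{URC25} would give $\PsP=\PP$, and hence place the polynomial hierarchy inside $\PP$ by Toda's theorem \cite{Tod91}.

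The proof is in Appendix~\ref{app:lower}. Cubic gates can multiply positions, but every fresh mode carries vacuum noise. We show that a pair of modes holding a large number and its approximate inverse can reduce the noise of other modes, and that the quieter modes can then hold a better pair. Polynomially many rounds give doubly exponentially small noise. A circuit can then apply a phase with exponentially many significant bits, and phase estimation reads any chosen block of those bits. Extracting bits of such numbers is $\#\mathsf P$-hard, as observed in \cite{ABKM09}.

Theorem~\ref{theo:bqp} shows that superexponential energy is needed for this, unless $\BQP=\PP$. Its proof, in Appendix~\ref{app:bqp}, stores each mode on a position grid and uses the quantum Fourier transform. This encoding is standard \cite{Zal98}. For bosonic circuits it has been used with cost polynomial in the energy for Gaussian and cubic gates \cite{MRB25}, and with polylogarithmic cost for Gaussian and conditional Gaussian gates \cite{LBL26}. A Fock-basis simulation of Gaussian and Kerr gates appears in \cite{PSHC26}. Our contribution here is a short error analysis that covers cubic gates at polylogarithmic cost and needs only the mean energy.

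\section{Discussion}\label{sec:discussion}

We have located the power of Gaussian and cubic phase gates between $\PsP$ and a fixed level of the counting hierarchy. These circuits outperform qubits exactly if $\BQP\ne\PP$, and they can do so only with superexponential energy. The circuits in our lower bound also rely on exact gates, so the bound describes the ideal model and does not suggest a practical advantage.

Theorem~\ref{theo:osc} makes no reference to bosons. It places a broad class of integrals in polynomially many variables in $\CH$, to exponentially many bits, and may be useful in real computation more generally.

Several questions remain. We have not counted the levels of $\CH$ that our algorithm uses, and we do not identify $\CVBQP$ exactly. The techniques that bring the existential theory of the reals down to the fourth level \cite{Mei26} may help. We also do not prove the converse of Theorem~\ref{theo:bqp}, since our simulation of $\BQP$ uses doubly exponential energy. Finally, it would be interesting to know how much gate noise brings the unrestricted model back inside $\BQP$.

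\section{Methods}\label{sec:methods}

\subsection{Complexity classes}

$\BQP$ is bounded-error polynomial time on qubits. $\PP$ contains the languages decided by the majority of the branches of a randomized polynomial-time machine. $\PsP=\mathsf P^{\PP}$ is polynomial time with an oracle that counts accepting branches. The counting hierarchy is the union of the levels $\mathsf C_0\mathsf P=\mathsf P$ and $\mathsf C_{k+1}\mathsf P=\PP^{\mathsf C_k\mathsf P}$. One has $\BQP\subseteq\PP\subseteq\PsP\subseteq\CH\subseteq\PSPACE$.

\subsection{Shallow computation}\label{sec:shallow}

Uniformity means that gates have names of length $\poly$, and that their types and connections can be decided in time $\poly$. Each layer of threshold gates then costs at most one level of $\CH$ \cite{ABKM09,AGS26}. All depths in this paper are absolute constants.

Iterated addition, iterated multiplication and division of integers are in uniform $\mathsf{TC}^0$ \cite{HAB02}, as are comparison, sorting and selection. So these operations are shallow on $\sexp$ rationals of $\sexp$ bits. By Kronecker substitution, sums and products of $\sexp$ polynomials of exponential size in the same variables are shallow too, and hence so are substitution and interpolation. Truncated power series give $e$, $\pi$ and $\sqrt\pi$ to precision $1/\eexp$. After reduction modulo $2\pi$ they also give $e^{it}$ for rational $|t|\le\eexp$. We may run $\sexp$ shallow computations in parallel, and constantly many in sequence.

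\subsection{Polynomial systems and roots}

\begin{restatable}[Products over solutions]{lem}{lemnorm}\label{lem:norm}
Let $H(u,z)$ and $G_j=z_j^{d_j}-g_j(u,z)$, $1\le j\le N$, be polynomials of exponential size, with $d_j\ge1$. Suppose that the variables $z_j$ have positive integer weights $\lambda_j\le\sexp$ such that every monomial of $g_j$ has $z$-weight less than $\lambda_jd_j$. Then $\prod_\zeta H(u,\zeta)$, taken with multiplicity over the $d_1\cdots d_N$ solutions of $G(u,\zeta)=0$, is a polynomial in $u$ of exponential size and can be computed shallowly.
\end{restatable}

\begin{restatable}[Roots]{lem}{lemroots}\label{lem:roots}
The complex roots of a monic univariate polynomial of exponential size can be listed shallowly, with multiplicity, to precision $1/\eexp$.
\end{restatable}

\noindent Both are proved in Appendix~\ref{app:algebra}. Lemma~\ref{lem:norm} is a weighted form of the trace computation in \cite{Mei26}; see also \cite{AGS26} for general resultants. Lemma~\ref{lem:roots} labels roots by their rank using rational approximations of the sign function \cite{New64}, a device applied to real roots in \cite{Mei26}.

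We also use Ostrowski's theorem \cite[Appendix A]{Ost66} in the following form. If two monic polynomials of degree $D$ have coefficients of modulus at most $M\ge1$ that differ by at most $\delta$, then their roots can be matched within distance $4DM\delta^{1/D}$.

\subsection{Interpolation nodes}\label{sec:nodes}

Let $\sigma_1,\dots,\sigma_K\in[0,1]$ be rationals within $1/(4K^3)$ of the Chebyshev nodes of $[0,1]$, whose Lebesgue constant is at most $K$. For $\deg p<K$, Markov's inequality $\|p'\|_\infty\le2K^2\|p\|_\infty$ gives $\|p\|_\infty\le K\max_i|p(\sigma_i)|+\|p\|_\infty/2$. So the $\sigma_i$ are distinct, and their Lagrange polynomials satisfy
\begin{equation}\label{eq:lebesgue}
\sum_{i=1}^K|L_i|\le2K\quad\text{on }[0,1].
\end{equation}

\subsection{Growth of Hodge norms}\label{sec:hodge}

We use the following standard facts \cite{Voi02}. Let $X_t\subset\mathbb P^{N+1}$ be a holomorphic family of smooth hypersurfaces of degree $d$ over a disc, each with the Fubini--Study metric. Each $X_t$ has volume $d\cdot\mathrm{vol}(\mathbb P^N)$. The primitive cohomology groups $H^N_{\mathrm{prim}}(X_t,\C)$ form a polarized variation of Hodge structure of rank $r\le d^{N+1}$. The Hodge norm $\|v\|_t$ of a class is the $L^2$ norm of its harmonic representative.

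Let $v$ be the primitive part of the class of a closed $N$-form $\tau$, and let $\omega$ be a holomorphic $N$-form. Harmonic projection and the Lefschetz decomposition are orthogonal, and $\omega$ is primitive, so
\begin{equation}\label{eq:hodgefacts}
\|v\|_t\le\|\tau\|_{L^2},\qquad
\int_{X_t}\tau\wedge\omega=\int_{X_t}v\wedge\omega,\qquad
\Bigl|\int_{X_t}v\wedge\omega\Bigr|\le\|v\|_t\,\|\omega\|_{L^2}.
\end{equation}

The deeper input is Simpson's basic estimate \cite{Sim90}, with the explicit constant of Sabbah and Schnell \cite[Section 2.3]{SS22}. It states that the Higgs field $\theta$ of a polarized variation of Hodge structure of rank $r$ on $0<|t|<1$ satisfies
\begin{equation}\label{eq:simpson}
\|\theta_{\partial/\partial t}\|\le\frac{C_0}{|t|\,\bigl|\log|t|\bigr|},\qquad C_0=\frac12\binom{r+1}3^{1/2}.
\end{equation}

\begin{lem}\label{lem:hodge}
Let $v$ be a flat section of a polarized variation of Hodge structure of rank $r$ on the disc $|t-t_0|<2\varrho$. Then $\|v\|_t\le e^{2r^2}\|v\|_{t_0}$ for $|t-t_0|\le\varrho$.
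\end{lem}
\begin{proof}
Rescale to the unit disc. For $|t|\le1/2$, apply \eqref{eq:simpson} to the punctured disc of radius $1/3$ centred at $t+1/6$. This gives $\|\theta_{\partial/\partial t}\|\le6C_0/\log2\le9C_0$ at $t$. The flat connection is the sum of $\theta$, its adjoint, and a connection that preserves the Hodge metric. Hence $\bigl|d\log\|v\|_t\bigr|\le18C_0|dt|$ for $v\neq0$. Integrate along a radius and use $9C_0\le2r^2$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:normal}}\label{app:normal}

\lemnormal*
\begin{proof}
Cubic gates are elementary, and $\hat F^\dagger=\hat F^3$. Linear phases and their conjugates by $\hat F$ give all displacements. Quadratic phases and their conjugates give the shears
\[
S_-(Y)=\begin{pmatrix}I&0\\Y&I\end{pmatrix},\qquad S_+(Y)=\begin{pmatrix}I&Y\\0&I\end{pmatrix},\qquad Y=Y^{\mathsf T}.
\]
Let $S=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ be symplectic. Then $(A+iB)(A+iB)^\dagger=AA^{\mathsf T}+BB^{\mathsf T}$ is positive definite, so $\det(A+\lambda B)$ is a nonzero polynomial in $\lambda$ of degree at most $m$. Choose $\lambda\in\{0,\dots,m\}$ for which $A_1=A+\lambda B$ is invertible. Then
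\[
S\,S_-(\lambda I)=S_-\bigl((C+\lambda D)A_1^{-1}\bigr)\,\diag(A_1,A_1^{-\mathsf T})\,S_+(A_1^{-1}B).
\]
Gaussian elimination writes $A_1$ in polynomial time as a product of diagonal matrices, transpositions and transvections. A transvection is a symmetric matrix times a transposition, so $A_1$ is a product of invertible symmetric matrices $Y$. For each of these,
\[
S_+(Y)\,S_-(-Y^{-1})\,S_+(Y)=\diag(Y,Y^{-1})\begin{pmatrix}0&I\\-I&0\end{pmatrix},
\]
and the last matrix is a Fourier transform. This gives the normal form.

The doubly exponential energy bound is as in \cite{CJMM26}. Conjugation by an elementary gate maps each quadrature to a polynomial of degree at most two in the quadratures, whose coefficients have $\ell^1$ norm at most $M=\sexp$. After $j$ gates, the degree is at most $2^j$ and the norm is at most $M^{2^j}$. A product of $k$ quadratures maps the vacuum to a vector of norm at most $(2k)^{k/2}$. Hence all second moments are at most $\eexp$.

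Finally, within the decomposition of one Gaussian gate, every partial product is Gaussian with entries at most $\sexp$. It maps states of energy $\sexp$ to states of energy $\sexp$.
\end{proof}

\section{Proof of Lemma~\ref{lem:path}}\label{app:path}

\lempath*
\begin{proof}
Write the normal form as $\hat D_J\hat F\hat D_{J-1}\cdots\hat F\hat D_0$ with $\hat D_j=e^{if_j(\hat q)}$. Put $c(q)=\prod_l(1+q_l^2/\Lambda^2)^{-1}$, so that $0\le1-c(q)\le\sum_l|q_l|/\Lambda$. Replace each $\hat D_j$ by the contraction $c(\hat q)\hat D_j$. By Lemma~\ref{lem:normal} and a telescoping sum, the output vector changes by at most $\eexp/\Lambda$. Fix an integer $\Lambda\le\eexp$ for which $P(\nu)$ changes by at most $\varepsilon/2$. The new output and probability are
\begin{align*}
\psi(x_J)&=(2\pi)^{-mJ/2}\int\varphi_0^{\otimes m}(x_0)\prod_{j=0}^Jc(x_j)e^{if_j(x_j)}\prod_{j=1}^Je^{-ix_j\cdot x_{j-1}}\,dx_0\cdots dx_{J-1},\\
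P'(\nu)&=\int\varphi_\nu(u)\varphi_\nu(u')\,\psi(u,v)\overline{\psi(u',v)}\,du\,du'\,dv .
\end{align*}
Substituting the first line into the second gives an integral in $n=\poly$ real variables. It converges absolutely, since each variable $x$ carries at least one factor $(1+x^2/\Lambda^2)^{-1}$. Rescaling by $x=\Lambda y$ gives $P'(\nu)=C'\int g\,e^{if}d\mu^n$. Here $f$ is cubic, $C'\le\eexp$ has the stated form, and $g$ is a product of $\poly$ univariate factors. Each factor is either $(1+y^2)^{-1}$ or $H_k(x)e^{-u}$, where $u=x^2/2$ and $H_k$ is the Hermite polynomial of degree $k\in\{0,\nu\}$.

Replace $e^{-u}$ by $1/E(u)$, where $E(u)=\sum_{l\le12j}u^l/l!\ge1$ and $j\ge\max(1,\nu)$. We have $|H_k(x)|\le C_k(1+u)^k$ with $C_k\le\eexp$. For $u\le2j$,
\[
0\le\frac1{E(u)}-e^{-u}\le\frac{u^{12j+1}}{(12j+1)!}\le2^{-12j}.
\]
For $u>2j$, we use $e^u\ge E(u)\ge(u/j)^j$ to get $(1+u)^k/E(u)\le(4j)^k2^{-j}$. So each factor changes by at most $C_k(4j)^k2^{-j}$, uniformly on $\R$. For a suitable $j\le\sexp$, the total change in $P'(\nu)$ is at most $\varepsilon/2$. The new amplitude is a rational function of exponential size, with denominator at least $1$ and modulus at most $\eexp$. Moving this last bound into the constant makes it admissible.
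\end{proof}

\paragraph{Other gate descriptions.} The upper bounds also hold when phase shifters, beam splitters and squeezers are given by rational angles $\vartheta$ and squeezing parameters $|\xi|\le\poly$. After removing quarter turns so that $\cos\vartheta\ge1/2$, the decomposition of Appendix~\ref{app:normal} applies with $\lambda=0$. Its coefficients have modulus at most $\sexp$, and are fixed polynomials in $\sin\vartheta$, $(\cos\vartheta)^{\pm1}$ and $e^{\pm\xi}$. The coefficients of $f$ can thus be rounded shallowly to $\sexp$ bits. This changes the integral by $1/\eexp$, because $\mu^n$ has mass at most $n/Y$ outside $[-Y,Y]^n$. In Appendix~\ref{app:bqp}, $\poly$ bits suffice.

\section{Proof of Lemma~\ref{lem:pieces}}\label{app:pieces}

\lempieces*
\begin{proof}
By adding a dummy variable we may assume $N\ge1$. All bounds below are uniform in $x\in[-T,T]^k$.

\medskip\noindent\textbf{Step 1: perturbation.}
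Write $R=h/Q$, and let $2\ell$ bound the degrees of $h$ and $Q$ in each variable. Substitute $y_j=\tan(\vartheta_j/2)$ and $z_j=e^{i\vartheta_j}$, which turns $\mu^N$ into the uniform measure on the torus $|z_j|=1$. Multiplying $h$ and $Q$ by $\prod_j\cos^{2\ell}(\vartheta_j/2)$ gives Laurent polynomials $h^\circ$ and $Q^\circ$ in $z$, with exponents in $[-\ell,\ell]$ and coefficients in $\Q[i][x,t]$. On the torus, for real $x$ and $t$, we have $|h^\circ|\le Q^\circ$ and $Q^\circ\ge\prod_j(1+y_j^2)^{-\ell}$. Put $Z=z_1\cdots z_N$ and
\[
d=4(\ell+1)(N+1),\quad Y=\frac{8N}\varepsilon,\quad\eta=\frac\varepsilon8(1+Y^2)^{-\ell N},\quad\eta'=\frac{\eta^3}{T^d+N}.
\]
Define
\begin{equation}
W=(Q^\circ+\eta)^2+\eta'Z^{-2\ell-2}\Bigl(t^d+\sum_jz_j^d\Bigr),\qquad
\tilde F(x,t)=\int\frac{h^\circ}{\sqrt W}\,\frac{d\vartheta}{(2\pi)^N},
\end{equation}
with the principal square root. On the torus, for $t\in[-T,T]$, we have $W=(Q^\circ+\eta)^2(1+\xi)$ with $|\xi|\le\eta$. So $\re W\ge\eta^2/2$, and $\tilde F(x,\cdot)$ is real analytic on $[-T,T]$ with Lipschitz constant at most $\eexp$. Moreover $|h^\circ/\sqrt W-R|\le\min(2,\eta+\eta/Q^\circ)$. Splitting the integral according to whether $\max_j|y_j|\le Y$ gives
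\begin{equation}\label{eq:perturb}
|F-\tilde F|\le\eta+\eta(1+Y^2)^{\ell N}+2N/Y\le\varepsilon/2 .
\end{equation}

\medskip\noindent\textbf{Step 2: breakpoints.}
The polynomial $\Phi=Z^{2\ell+2}W/\eta'$ equals $t^d+\sum_jz_j^d$ plus terms whose total degree in $(t,z)$ is at most $4\ell+N(4\ell+2)<d$. The equations $d^{-1}\partial\Phi/\partial z_j=0$ therefore satisfy the hypothesis of Lemma~\ref{lem:norm} with unit weights. So we can shallowly compute the product of the critical values,
\[
\Delta_0(x,t)=\prod_{\zeta:\ \nabla_z\Phi(x,t,\zeta)=0}\Phi(x,t,\zeta).
\]
For fixed $x$, the critical points satisfy $\|\zeta\|_\infty^{d-1}=O(\max(1,|t|,\|\zeta\|_\infty)^{d-2})$. As $t\to\infty$ we get $\|\zeta\|_\infty=o(|t|)$, so each critical value is $t^d(1+o(1))$. Hence $\Delta_0$ is monic in $t$, of degree $D=d(d-1)^N$. Set $\Delta=t\,\Delta_0\overline{\Delta_0}$, where the bar conjugates the coefficients.

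Choose a rational $\delta\le1$ with $1/\delta\le\eexp$ such that $\tilde F(x,\cdot)$ varies by at most $\varepsilon/2$ on intervals of length $2\delta$. The roots $\rho$ of $\Delta(x,\cdot)$ are bounded by $\eexp$, so there is $J\le\sexp$ with $\delta(5/4)^J>T+|\rho|$ for all of them. Let $\mathcal C=\{\pm\delta(5/4)^j:0\le j\le J\}$.

Let $I$ be as in the statement. For each root $\rho$, the interval $I-\re\rho$ lies either in $[-\delta,\delta]$ or in $\pm[c,5c/4]$ for some $c>0$. Taking $\rho=0$ gives the claim on $1+t^2$. If $|I|\le2\delta$, then $F(x,\cdot)$ is within $\varepsilon$ of a constant on $I$, by \eqref{eq:perturb}.

Assume from now on that $|I|>2\delta$. Then the second case holds for every root, so all roots are at distance at least $4|I|$ from the midpoint $t_0$ of $I$. In particular,
\begin{equation}\label{eq:disc}
\Delta_0(x,t)\ne0\ \text{ for }|t-t_0|<4|I|,\qquad|\Delta_0(x,t)|\ge\delta^D\ \text{ for }|t-t_0|\le2|I| .
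\end{equation}
We will show that $\tilde F(x,\cdot)$ extends holomorphically to the first disc and is bounded by $\eexp$ on the second. By Cauchy's estimates, its Taylor polynomial of degree $K-1$ at $t_0$ then has error at most $\eexp\cdot4^{-K}$ on $I$. This is at most $\varepsilon/2$ for some $K\le\sexp$, which proves the lemma.

\medskip\noindent\textbf{Step 3: $\tilde F$ is a period.}
Fix $x$. Let $\Phi^h(z_0,z)$ be the homogenization of $\Phi$ to degree $d$ in the variables $z$, and let
\[
X_t=\{\Psi=0\}\subset\mathbb P^{N+1},\qquad\Psi(z_0,z,w)=w^d-\Phi^h(z_0,z).
\]
A singular point has $w=0$. It cannot have $z_0=0$, because there $\partial\Phi^h/\partial z_j=d\cdot z_j^{d-1}$. So it gives a critical point of $\Phi$ with value zero. By \eqref{eq:disc}, $X_t$ is smooth for $|t-t_0|<4|I|$.

The polynomial $H=Z^\ell h^\circ$ has degree at most $2\ell N$ in $z$. Thus $B=d\cdot Hw^{d/2-1}$ has degree at most $d-N-2$ in $(z,w)$, and we homogenize it to that degree. The Poincar\'e residue of $B/\Psi$ is a holomorphic $N$-form $\omega_t$ on $X_t$ that depends holomorphically on $t$. In the chart $z_0=1$ it is
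\[
\omega_t=\frac{B\,dz_1\wedge\dots\wedge dz_N}{\partial\Psi/\partial w}=\frac{H\,dz_1\wedge\dots\wedge dz_N}{w^{d/2}} .
\]

Near the torus, $W$ has Lipschitz constant at most $\eexp$ in $z$. So there is $\sigma\le1$ with $1/\sigma\le\eexp$ such that $\re W>0$ on the region $\bigl|\log|z_j|\bigr|\le\sigma$, $1\le j\le N$, at $t=t_0$. This persists for complex $t$ near $t_0$. Over the interior of that region, the points of $X_t$ with $w^{d/2}=Z^{\ell+1}\sqrt{W/\eta'}$ form an open set $\mathcal U_t$, which is an unramified cover with $d/2$ sheets. Let $\chi$ be a smooth function with compact support in $(-\sigma,\sigma)$, with $0\le\chi\le1/\sigma$ and $\int\chi=1$. Put
\[
\tau_t=\frac2d\bigwedge_{j=1}^N\chi(\log|z_j|)\,d\log|z_j|\quad\text{on }\mathcal U_t,
\]
and extend it by zero to $X_t$. This formula defines a smooth closed form on the total space of the family near $t_0$, so the class of $\tau_t$ is flat. Let $v$ be its primitive part, extended as a flat section over the disc $|t-t_0|<4|I|$.

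On $\mathcal U_t$ we have $\omega_t=\sqrt{\eta'}\,(h^\circ/\sqrt W)\bigwedge_jdz_j/z_j$. By Cauchy's theorem, the integral of this form over a torus $|z_j|=\text{const}$ in the region does not depend on the radii. Fubini's theorem and \eqref{eq:hodgefacts} give, for $t$ near $t_0$,
\begin{equation}\label{eq:period}
\tilde F(x,t)=\frac{\pm1}{(2\pi i)^N\sqrt{\eta'}}\int_{X_t}v\wedge\omega_t .
\end{equation}
The right-hand side is holomorphic on the whole disc. It agrees with $\tilde F$ on $I$ by real analyticity.

\medskip\noindent\textbf{Step 4: the norm of $v$.}
On $\mathcal U_{t_0}$, the quantities $|z_j|^{\pm1}$ and $|w|$ are at most $\eexp$, so the Euclidean and Fubini--Study metrics agree there up to a factor $\eexp$. Hence $\|\tau_{t_0}\|_{L^2}\le\eexp$, and $\|v\|_{t_0}\le\eexp$ by \eqref{eq:hodgefacts}. The rank is at most $d^{N+1}\le\sexp$. Lemma~\ref{lem:hodge} now gives $\|v\|_t\le\eexp$ for $|t-t_0|\le2|I|$.

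\medskip\noindent\textbf{Step 5: the norm of $\omega_t$.}
Let $|t-t_0|\le2|I|$, so that $|t|\le5T$. Let $M\le\eexp$ bound the $\ell^1$ norms of the coefficients of $\Phi$ and of its first derivatives, as polynomials in $z$. Take $u=(z_0,z,w)$ with $\Psi(u)=0$ and $\|u\|_\infty=1$, and put $g=\|\nabla\Psi(u)\|_\infty>0$. We claim that $1/g\le\eexp$.

Let $\kappa=3NM^{d+1}g$. We may assume $\kappa<1$, since otherwise the claim holds. Then $d|w|^{d-1}\le g<1$, so $|w|<1$ and $|\Phi^h(z_0,z)|=|w|^d\le g$. Either $|z_0|=1$, or $|z_j|=1$ for some $j\ge1$. In the second case, the derivative in $z_j$ gives $d\le g+M|z_0|$. So $|z_0|\ge1/M$ in both cases. The point $\zeta=z/z_0$ thus has $\|\zeta\|_\infty\le M$, and $\Phi$ and its first derivatives have modulus at most $M^dg$ there. Consequently the affine function
\[
A(z)=\Phi(\zeta)+\nabla\Phi(\zeta)\cdot(z-\zeta)
\]
has coefficients of $\ell^1$ norm at most $\kappa$.

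Let $\beta(\lambda)$ be the product of the critical values of $\Phi+(\lambda-1)A$. It is a polynomial in $\lambda$, by formula \eqref{eq:residue} below. It equals $\Delta_0(x,t)$ at $\lambda=1$. It vanishes at $\lambda=0$, where $\zeta$ is a critical point with value zero. For $|\lambda|\le1/\kappa$, the coefficients of $\Phi+(\lambda-1)A$ have $\ell^1$ norm at most $M+2$. The critical equation for a coordinate of largest modulus then bounds all coordinates of the critical points by $M+2$, so $|\beta(\lambda)|\le(M+2)^{2D}$. The Schwarz lemma and \eqref{eq:disc} yield
\[
\delta^D\le|\beta(1)|\le(M+2)^{2D}\kappa,
\]
which proves the claim.

Now work in the affine chart of a coordinate of $u$ that has modulus one. By Euler's identity $\sum_ju_j\partial_j\Psi(u)=0$, some other coordinate $u_j$ has $|\partial_j\Psi(u)|\ge g/(N+1)$. In this chart, $\omega_t$ is $\pm B/\partial_j\Psi$ times the wedge of the differentials of the remaining $N$ coordinates. On the unit polydisc we have $|B|\le\eexp$, and the two metrics agree up to a factor $\poly$. So $\omega_t$ has pointwise norm at most $\eexp$, and $\|\omega_t\|_{L^2}\le\eexp$.

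By \eqref{eq:hodgefacts} and Steps 4 and 5, the right-hand side of \eqref{eq:period} is at most $\eexp$ in modulus for $|t-t_0|\le2|I|$, as required.
\end{proof}

\section{Proof of Lemma~\ref{lem:rational}}\label{app:rational}

\lemrational*
\begin{proof}
Let $F_k(x_1,\dots,x_k)$ be the integral of $R$ over its last $n-k$ variables. Then $|F_k|\le1$, $F_n=R$, and $F_0$ is the number we want. Put $T=2^{2^s}$ and $\varepsilon=T^{-2}$. It suffices to reach error $\sexp/T$, since $s$ may be replaced by any larger polynomial in $s$.

\medskip\noindent\textbf{The quadrature rule.}
For each $k$, apply Lemma~\ref{lem:pieces} to $R/(1+x_k^2)$ with $t=x_k$. This gives $\Delta_k$, $\mathcal C_k$ and a common bound $K$. For $x\in[-T,T]^{k-1}$, list the breakpoints with multiplicity, move those outside $[-T,T]$ to the nearer endpoint, add $\pm T$, and sort. The result is a list $b_0(x)\le\dots\le b_J(x)$ whose length does not depend on $x$. For $a=(j,i)$ define
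\begin{equation}
t_{k,a}(x)=b_{j-1}+\sigma_i(b_j-b_{j-1}),\qquad
w_{k,a}(x)=\frac{b_j-b_{j-1}}{\pi(1+t_{k,a}(x)^2)}\int_0^1L_i .
\end{equation}
On each piece, $1+t^2$ varies by a factor of at most $2$, and $F_k(x,t)/(1+t^2)$ is within $\varepsilon$ of a polynomial of degree less than $K$. By \eqref{eq:lebesgue}, we get $\sum_a|w_{k,a}(x)|\le4K$ and
\[
\Bigl|F_{k-1}(x)-\sum_aw_{k,a}(x)F_k(x,t_{k,a}(x))\Bigr|\le\frac2{\pi T}+\frac{2T(1+2K)\varepsilon}\pi\le\frac{4K}T .
\]
For $\mathbf a=(a_1,\dots,a_n)$, define the node $\xi^{\mathbf a}\in[-T,T]^n$ recursively by $\xi^{\mathbf a}_k=t_{k,a_k}(\xi^{\mathbf a}_{<k})$. Applying the last two bounds $n$ times gives
\begin{equation}\label{eq:cubature}
\Bigl|F_0-\sum_{\mathbf a}R(\xi^{\mathbf a})\prod_kw_{k,a_k}(\xi^{\mathbf a}_{<k})\Bigr|\le\frac{n(4K)^n}T\le\frac{\sexp}T .
\end{equation}

Let $D\ge2$, with $D\le\sexp$, bound the total degrees of the $\Delta_k$. Taking real parts, moving points to the endpoints and sorting are all $1$-Lipschitz in the maximum norm. Ostrowski's theorem therefore gives $1\le M\le\eexp$ such that
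\begin{equation}\label{eq:holder}
|t_{k,a}(x)-t_{k,a}(x')|+|w_{k,a}(x)-w_{k,a}(x')|\le M\|x-x'\|_\infty^{1/D}
\end{equation}
on the cube. At rational points, these functions can be approximated shallowly by Lemma~\ref{lem:roots}. Also, $R$ has Lipschitz constant at most $\eexp$ on the cube. The sum in \eqref{eq:cubature} has $\sexp$ terms, so it remains to find every $\xi^{\mathbf a}$ to precision $1/\eexp$.

\medskip\noindent\textbf{The list of candidates.}
For real $x$, the roots of $\Delta_k(x,\cdot)$ are closed under conjugation. Each $b_j(x)$ is thus either $\pm T$ or of the form $(\rho+\rho')/2+c$, with roots $\rho,\rho'$ and $c\in\mathcal C_k$. So $t_{k,a}(x)$ is the value, at some four roots, of a rational affine form from an explicit list of $\sexp$ forms.

For each of the $\sexp$ choices of forms $(A_1,\dots,A_n)$, consider the following system in unknowns $z_k=(z_{k1},\dots,z_{k4})$:
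\[
\Delta_k\bigl(A_1(z_1),\dots,A_{k-1}(z_{k-1}),z_{ki}\bigr)=0,\qquad1\le k\le n,\quad1\le i\le4 .
\]
Give $z_{ki}$ the weight $(D+1)^k$. The equation indexed by $(k,i)$ is monic in $z_{ki}$, and its other coefficients have weight at most $D(D+1)^{k-1}<(D+1)^k$. So Lemma~\ref{lem:norm} applies, and computes the monic polynomials $\prod_\zeta(u-A_k(\zeta_k))$ in $u$. Every coordinate of every node is a root of one of these polynomials.

Approximate all their roots within $\delta_1$ by Lemma~\ref{lem:roots}, take real parts, and move them into $[-T,T]$. This gives a list $\mathcal A$ of $\sexp$ rationals, such that each node is within $\delta_1$ of a point of $\mathcal A^n$.

\medskip\noindent\textbf{Selection.}
Given $\delta\le1$ with $1/\delta\le\eexp$, choose $\delta_1$ so that $\delta_1+M\delta_1^{1/D}\le\delta/4$. For all $\mathbf a$, all $x\in\mathcal A^n$ and all $k$ in parallel, compute $|x_k-t_{k,a_k}(x_{<k})|$ within $\delta/4$. Accept $x$ for $\mathbf a$ if all $n$ computed values are at most $\delta/2$.

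By \eqref{eq:holder}, any point within $\delta_1$ of $\xi^{\mathbf a}$ is accepted, so some point is. Conversely, an accepted point satisfies
\[
|x_k-\xi^{\mathbf a}_k|\le\delta+M\|x_{<k}-\xi^{\mathbf a}_{<k}\|_\infty^{1/D}
\]
for every $k$. Induction gives $\max_{j\le k}|x_j-\xi^{\mathbf a}_j|\le4M^2\delta^{1/D^k}$. Since $D^n\le\sexp$, a value of $\delta$ with $\sexp$ bits achieves any precision $1/\eexp$. Each of the four stages of Algorithm~\ref{algo:quad} is therefore shallow.
\end{proof}

\section{Proofs of Lemmas~\ref{lem:norm} and~\ref{lem:roots}}\label{app:algebra}

\lemnorm*
\begin{proof}
Let $D=d_1\cdots d_N$, and let $\mathcal J=\det(\partial G_j/\partial z_l)$, a sum of $N!\le\sexp$ products. For systems whose weighted leading forms are pure powers, the sum of a polynomial over the solutions is given by the global residue formula \cite{CDS96}:
\begin{equation}\label{eq:residue}
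p_k:=\sum_\zeta H(u,\zeta)^k=[z_1^{-1}\cdots z_N^{-1}]\;H^k\mathcal J\prod_{j=1}^N\sum_{a\ge0}\frac{g_j^a}{z_j^{d_j(a+1)}} .
\end{equation}
The brackets extract a coefficient, and the formula holds for arbitrary complex coefficients. Each factor $g_j/z_j^{d_j}$ lowers the weight by at least one, and $\mathcal J$ has weight at most $\sum_j\lambda_j(d_j-1)$. So only indices $a$ up to the weight of $H^k$ contribute, and this weight is at most $\sexp$ for $k\le D$. Hence $p_1,\dots,p_D$ can be computed shallowly. By Newton's identities, the desired product is $(-1)^D$ times the coefficient of $v^D$ in
\[
\sum_{j=0}^D\frac1{j!}\Bigl(-\sum_{k=1}^D\frac{p_kv^k}k\Bigr)^j .\qedhere
\]
\end{proof}

\lemroots*
\begin{proof}
Let $p$ have roots $\rho_1,\dots,\rho_D$. For polynomials $A$ and $B$ with $B(\rho_j)\ne0$, possibly depending on a parameter, Lemma~\ref{lem:norm} computes $\prod_j(B(\rho_j)+vA(\rho_j))=c_0+c_1v+\cdots$. It therefore computes $\sum_jA(\rho_j)/B(\rho_j)=c_1/c_0$.

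By the standard bounds on the size and separation of roots \cite[Chapter 10]{BPR06}, there is $L\le\sexp$ such that every nonzero difference of roots has modulus in $[2^{-L},2^{L-1}]$. Put $\kappa=1/(8D^2)$ and
\[
Z(z)=\prod_{j=-L}^L(z+2^j)^K,\qquad S(z)=\frac{Z(z)-Z(-z)}{Z(z)+Z(-z)} .
\]
Suppose that $2^{-L}\le|z|\le2^L$ and $\re z\ge\kappa|z|$. Then every ratio $|2^j-z|^2/|2^j+z|^2$ is at most $1$, and it is at most $1-8\kappa/9$ when $2^j$ is within a factor two of $|z|$. So $S(z)$ approximates $1$ to precision $1/\eexp$ for a suitable $K\le\sexp$. Also $S$ is odd, with $S(0)=0$.

Consider the multipliers $u=1+ij/D^2$ for $0\le j\le D^2$. Their arguments lie in $[0,\pi/4]$ and differ by at least $1/(2D^2)$. So a nonzero difference of roots $\beta$ satisfies $|\re(u\beta)|<\kappa|u\beta|$ for at most one $u$. Hence some $u$ satisfies the reverse inequality for all differences. For this $u$, the rational function
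\[
r(z)=\sum_jS\bigl(u(z-\rho_j)\bigr)
\]
can be computed shallowly, with a denominator that does not vanish at the roots. At a root $\rho$, it approximates the integer $\sum_j\sgn\re(u(\rho-\rho_j))\in[-D,D]$. Distinct roots receive distinct integers.

Let $L_k$ be the Lagrange polynomials of the points $-D,\dots,D$. Compute $\sum_jL_k(r(\rho_j))$ and round it to an integer $m_k$. This is the multiplicity of the root labelled $k$, or zero if there is none. If $m_k>0$, then $m_k^{-1}\sum_j\rho_jL_k(r(\rho_j))$ approximates that root to precision $1/\eexp$, and we output it $m_k$ times.

Run this procedure for all $u$ in parallel, discarding runs that divide by zero. Keep the first output $\tilde\rho_1,\dots,\tilde\rho_D$ for which the coefficients of $\prod_j(z-\tilde\rho_j)$ are within $\delta$ of those of $p$. For any $\delta\ge1/\eexp$, such an output exists when $K\le\sexp$ is large enough. For small enough $\delta$, Ostrowski's theorem shows that it has the required precision.
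\end{proof}

\section{Proof of Theorem~\ref{theo:lower}}\label{app:lower}

\theolower*
\begin{proof}
Here $s$ is the input length. A \emph{program} is a straight-line program of length $\poly$, with operations $+,-,\times$ and rational constants of $\poly$ bits. It computes a polynomial of degree $\sexp$ with coefficients at most $\eexp$.

For $k\notin\{i,j\}$ and rational $c$, the update of positions $q_k\leftarrow q_k+cq_iq_j$ is generated by $\hat q_i\hat q_j\hat p_k$. It is an exact product of Gaussian and cubic gates (see also \cite{KQ21}), by the identity
\[
24xyz=(x+y+z)^3-(x+y-z)^3-(x-y+z)^3-(-x+y+z)^3 .
\]
The updates $q_k\leftarrow q_k+cq_i$ and $q_k\leftarrow q_k+c$ are Gaussian. All these gates act by changes of variables that preserve volume, so their effect on the distribution of positions can be followed classically.

\medskip\noindent\textbf{Step 1: quiet modes.}
Squeeze $\poly$ auxiliary modes so that, except with probability $2^{-s}$, all their positions have modulus at most $10^{-3}$. We work on this event. Call a pair of positions $(a,b)$ \emph{good} if $a\ge4$ and $|1-ab|\le1/(4a)$. Displacing two modes by $5$ and $1/5$ gives a good pair.

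Given a good pair and two more positions with $|x|,|y|\le\delta$, apply $y\leftarrow y+ax$ and then $x\leftarrow x-by$. The pair is unchanged. The new value of $x$ is $(1-ab)x-by$, in terms of the old values, and has modulus at most $2\delta/a\le\delta/\sqrt a$. A binary tree of depth $8$ thus turns $256$ fresh modes into one whose position is at most $\eta=10^{-3}a^{-4}$ in modulus.

Prepare four such modes $a',u,v,b'$. Add to them, in this order, $a^2$, $ab$, $b^2$ and $3v-2uv$. Then $|a'-a^2|\le\eta$ and $|b'-b^2(3-2ab)|\le8\eta$. With $\epsilon=1-ab$ we have $a^2b^2(3-2ab)=1-3\epsilon^2+2\epsilon^3$. Therefore
\[
|1-a'b'|\le\frac3{16a^2}+\frac1{32a^3}+9a^2\eta\le\frac{0.21}{a^2}\le\frac1{4a'} .
\]
So $(a',b')$ is good, and $a'-1\ge(a-1)^2$. After $k$ rounds, each of constant size, we have a good pair with $a\ge2^{2^k}$. With it we prepare $\poly$ \emph{quiet} modes, whose positions are zero to precision $1/\eexp$.

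\medskip\noindent\textbf{Step 2: programmed phases.}
Let a program compute $g(q)$ from the positions $q$ of some data modes. Run it with one quiet mode per instruction, apply $e^{i\hat q}$ to the mode holding the result, and run it backwards. The net effect is exactly multiplication by $e^{i\tilde g(q,y)}$. Here $y$ lists the positions of the quiet modes, $\tilde g$ is computed by a program, and $\tilde g(q,0)=g(q)$. For quiet enough modes, $|\tilde g(q,y)-g(q)|\le2^{-s}$ whenever $\|q\|_\infty\le2^s$.

Programs approximate $\sgn q$ to precision $1/\eexp$ for $2^{-s}\le|q|\le2^{s+1}$, by rescaling into $[-1,1]$ and iterating $x\mapsto(3x-x^3)/2$. They also approximate $\pi$ to precision $1/\eexp$, by the arithmetic--geometric mean iteration \cite{Bre76}. The inverses and square roots in that iteration have arguments in fixed positive intervals, and are computed by division-free Newton iterations. All these iterations converge quadratically.

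\medskip\noindent\textbf{Step 3: coins.}
Apply $e^{i\phi\sgn\hat q}$ and then the Fourier transform to a vacuum mode. The result is $\cos\phi\,\varphi_0+i\sin\phi\,\psi$, where $\psi$ is the Fourier transform of $\sgn(q)\varphi_0(q)$. The function $\psi$ is odd, continuous, and $O(1/|q|)$. Fix a rational $0<\kappa<1$ small enough that
\[
\alpha:=\int_{-\kappa}^\kappa\varphi_0^2\;>\;\beta:=\int_{-\kappa}^\kappa|\psi|^2,
\]
and let $c(q)=(\sgn(q+\kappa)-\sgn(q-\kappa))/2$. By parity, the bit $c(q)$ equals $1$ with probability $\alpha\cos^2\phi+\beta\sin^2\phi$. We call it a \emph{coin of angle $\phi$}.

\medskip\noindent\textbf{Step 4: counting with coins.}
Given positive integers $w_1,\dots,w_n,\tau$ in binary, computing the number $N_\tau$ of subsets of the $w_j$ with sum $\tau$ is $\#\mathsf P$-complete. Put $B=n+2$ and
\[
\xi=2^{-B(\tau+1)}\prod_j(1+2^{Bw_j})=\sum_kN_k2^{B(k-\tau-1)} .
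\]
Since $N_k\le2^n$, the fractional part of $\xi$ is $2^{-B}(N_\tau+\theta)$ with $0\le\theta\le1/3$. A program computes $\xi$ from the bits of the instance by repeated squaring, because $X^w=\prod_l(1+w^{(l)}(X^{2^l}-1))$, where the $w^{(l)}$ are the bits of $w$.

Repeated coins of angles $\pi2^j\xi$ and $\pi2^j\xi+\pi/4$ estimate the cosine and sine of $2\pi2^j\xi$ to any constant accuracy. Doing this for $0\le j\le B+2$ determines $\xi$ modulo $1$ within $2^{-B-3}$, by Kitaev's phase estimation procedure \cite{Kit95}. This determines $N_\tau$.

A $\PsP$ computation can therefore be carried out, with error probability at most $0.01$, by a polynomial-time algorithm that tosses $r=\poly$ coins $c_1,\dots,c_r$. Pad its queries to a fixed format and write its Boolean steps as polynomials. Then coin $j$ has angle $\pi\xi_j(c_1,\dots,c_{j-1})$ and the answer is a bit $o(c_1,\dots,c_r)$, where $\xi_j$ and $o$ are computed by programs that can be constructed in polynomial time.

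\medskip\noindent\textbf{Step 5: the circuit.}
Consider the following ideal circuit on vacuum modes $0,\dots,r$. For $j=1,\dots,r$, multiply the wave function by $e^{i\pi\xi_j(c(q_1),\dots,c(q_{j-1}))\sgn q_j}$, and apply the Fourier transform to mode $j$. Finally, multiply by $e^{14i\,o(c(q_1),\dots,c(q_r))\,q_0}$, and measure the particle number of mode $0$.

After its Fourier transform, mode $j$ meets only gates that are diagonal in $q_j$, so its position may be regarded as measured. Mode $0$ therefore ends in the vacuum if $o=0$, and in a coherent state of mean particle number $98$ if $o=1$. In the second case, Chebyshev's inequality gives $\nu\in[67,133]$ with probability at least $0.9$. With $a=E=66$ and $b=67$ in Definition~\ref{def:cvbqp}, the ideal circuit is correct with probability at least $0.89$.

At every stage of the ideal circuit, each position has density at most $2\varphi_0^2+2|\psi|^2$. So, except with probability $O(r2^{-s})$, all positions have modulus at most $2^s$ and are at distance at least $2^{-s}$ from $0$ and $\pm\kappa$. On this event, replacing $\sgn$ and $\pi$ by accurate enough programs changes each phase by at most $2^{-s}$. By Step 2, each ideal phase gate can then be replaced by Gaussian and cubic gates, with error $O(\sqrt r\,2^{-s/2})$ in norm on the ideal state tensored with the auxiliary state of Step 1. These $r+1$ errors sum to $o(1)$, which proves the theorem.
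\end{proof}

\section{Proof of Theorem~\ref{theo:bqp}}\label{app:bqp}

\theobqp*
\begin{proof}
By Lemma~\ref{lem:normal}, we may assume that the circuit consists of elementary gates, and that all intermediate states $\psi$ have energy at most $\mathcal E\le\sexp$. Let $\Pi$ be the projector onto positions in $[-\Lambda,\Lambda]^m$. Markov's inequality gives
\[
\|(1-\Pi)\psi\|\le\tau:=\sqrt{2\mathcal E+m}/\Lambda .
\]

Let $N$ be a power of two and $h=\sqrt{2\pi/N}$, with $h\le\Lambda\le Nh/4$. Use the grid points $jh$ for $-N/2\le j<N/2$, and write $[x]$ for the grid point nearest to $x$, coordinatewise. Let $V:(\C^N)^{\otimes m}\to L^2(\R^m)$ be the isometry that maps each basis vector to the normalized indicator function of the cube of side $h$ centred at its grid point.

\medskip\noindent\textbf{Phase gates.}
For $\hat D=e^{if(\hat q)}$, let $\tilde D$ apply the phase $e^{if}$ at the grid points. Then $\tilde DV^\dagger=V^\dagger e^{if([\hat q])}$, so
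\begin{equation}\label{eq:phaseerr}
\|V^\dagger\hat D\psi-\tilde DV^\dagger\psi\|\le2\tau+h\max_{[-2\Lambda,2\Lambda]^m}\|\nabla f\|_1 .
\end{equation}

\medskip\noindent\textbf{Fourier gates.}
Let $\tilde F$ apply to each register the discrete Fourier transform, with entries $N^{-1/2}e^{-2\pi ijk/N}$. On $[-\Lambda,\Lambda]^{2m}$, the kernel of $V\tilde FV^\dagger$ is $(2\pi)^{-m/2}e^{-i[x]\cdot[y]}$. Bounding the operator norm by the Hilbert--Schmidt norm gives
\[
\|\Pi(\hat F-V\tilde FV^\dagger)\Pi\|\le\tau':=2m\Lambda h\,(2\Lambda)^m .
\]
Both $\psi$ and $\hat F\psi$ are intermediate states, so $|\langle\hat F\psi,(\hat F-V\tilde FV^\dagger)\psi\rangle|\le4\tau+\tau'$. Thus $V^\dagger\hat F\psi$ and $\tilde FV^\dagger\psi$ have norm at most one, and their inner product is within $4\tau+\tau'$ of one. Hence
\begin{equation}\label{eq:fouriererr}
\|V^\dagger\hat F\psi-\tilde FV^\dagger\psi\|^2\le2(4\tau+\tau') .
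\end{equation}

Choose first $\Lambda\le\sexp$ and then $N\le\sexp$ so that the errors in \eqref{eq:phaseerr} and \eqref{eq:fouriererr} are at most $2^{-s}$ in norm. Each register has $\poly$ qubits. The gate $\tilde F$ consists of quantum Fourier transforms, and $\tilde D$ is implemented to accuracy $2^{-s}$ by reversible arithmetic on $\poly$ bits. We obtain a polynomial-size qubit circuit $\tilde U$ with
\[
\|V^\dagger\hat U\ket0^{\otimes m}-\tilde UV^\dagger\ket0^{\otimes m}\|\le\poly\cdot2^{-s}.
\]

\medskip\noindent\textbf{Input and measurement.}
Let $\nu$ and $1/\delta$ be at most $\poly$. The Hermite function $\varphi_\nu$ has $\langle\hat q^2\rangle=\langle\hat p^2\rangle=\nu+1/2$. By the inequalities of Markov and Poincar\'e, it is within $\delta$ in norm of a normalized step function $Vv_\nu$, whose $\poly$ steps are equal dyadic blocks of grid cells. The state $v_\nu$ is a product of a state of the leading qubits with $\poly$ nonzero, efficiently computable amplitudes and the uniform superposition of the other qubits. It can therefore be prepared in polynomial time.

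Let $\psi=\hat U\ket0^{\otimes m}$ and $\tilde\psi=\tilde Uv_0^{\otimes m}$. The unit vector $\tilde\psi$ is within $\delta'=m\delta+\poly\cdot2^{-s}$ of $V^\dagger\psi$. So $\re\langle V\tilde\psi,\psi\rangle\ge1-\delta'$, and $\|V\tilde\psi-\psi\|\le\sqrt{2\delta'}$. Repeated swap tests between $v_\nu$ and the first register of $\tilde\psi$ estimate $\|(\bra{v_\nu}\otimes\mathbb I)\tilde\psi\|^2$, which is within $O(\sqrt{\delta'})$ of $P(\nu)$. We can thus estimate $P(\nu)$ to any inverse polynomial precision. Summing over $\nu\in[b,b+E]$ decides the language.
\end{proof}

\end{document}
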